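\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{known}{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\frM}{\mathfrak{M}}
\newcommand{\reg}{\mathbf{1}_{\mathrm{reg}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title[Multi-parameter multiple ergodic averages]
{Pointwise convergence of multi-parameter\\ multiple ergodic averages: Distinct degrees}
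\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that multiple ergodic averages of commuting transformations along polynomials in several variables converge almost everywhere over boxes with independent side lengths, provided that the polynomials have distinct degrees in a weighted sense. For bounded functions this contains both the multi-parameter theorem of Bourgain, Mirek, Stein and Wright and the multilinear theorem of Kosz, Mirek, Peluse, Wan and Wright. It follows from an inverse theorem, with polynomial bounds, for the maximal function over all boxes.
\end{abstract}

\maketitle

\section{Introduction}
Let $T_1,\ldots,T_k$ be commuting invertible measure preserving transformations of a probability space $(X,\mu)$. We call this a \emph{system}. Given $P_1,\ldots,P_k\in\ZZ[n_1,\ldots,n_r]$ and $N\in[1,\infty)^r$, put
\[
\calA_N(f_1,\ldots,f_k)(x)=\EE_{n\in[N_1]\times\cdots\times[N_r]}\prod_{i=1}^kf_i\big(T_i^{P_i(n)}x\big).
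\]
For $k=r=1$, Bourgain \cite{B1} proved that these averages converge almost everywhere. His theorem has been extended in two directions.
\begin{known}[\cite{BMSW}, \cite{KMPWW}]
For bounded $f_1,\ldots,f_k$ the averages $\calA_N$ converge almost everywhere as $\min_jN_j\to\infty$ if $k=1$, and also if $r=1$ and the polynomials have distinct degrees.
\end{known}
The first case is due to Bourgain, Mirek, Stein and Wright. It belongs to the program for which Krause, Mirek and Trojan \cite{KMTr} proved their two-parameter version of Bourgain's logarithmic lemma. The linear part of this program, with arbitrary polynomial mappings, was recently completed in \cite{HKLMSW}. The second case is due to Kosz, Mirek, Peluse, Wan and Wright, after the bilinear theorems of Bourgain \cite{B2} and of Krause, Mirek and Tao \cite{KMTao}.

The question for $k,r\ge2$ is a part of the Furstenberg--Bergelson--Leibman conjecture \cite{BL}, in the multi-parameter form given in \cite{BMSW}. Convergence in norm is known \cite{W,ZK}. We know of no earlier pointwise theorem for such averages in general systems with independent side lengths, apart from cases that reduce to $k=1$ or $r=1$. The purpose of this article is to prove the distinct degree case for all $k$ and $r$.

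When the sides are independent, degrees have to be measured with weights. Let $\supp P$ be the set of exponents occurring in $P$. For $a\in[0,\infty)^r\setminus\{0\}$ put $\deg_aP=\max\{a\cdot\gamma:\gamma\in\supp P\}$, and let $P^a$ be the sum of the terms of $P$ at which the maximum is attained. We call $a$ \emph{non-resonant} if there is $w\in\NN_0^r$, with the same support as $a$, such that
\begin{equation}\label{eq:nr}
P_i^w=P_i^a\text{ for all $i$,}\qquad \deg_wP_1,\ldots,\deg_wP_k\text{ are positive and distinct.}
\end{equation}
The family $P_1,\ldots,P_k$ is \emph{non-resonant} if every $a$ is. Our first main result is the following.

\begin{maintheorem}\label{thm:A}
Let $P_1,\ldots,P_k$ be non-resonant and let $f_i\in L^{p_i}(X)$ with $\sum_i1/p_i<1$. Then, in every system, $\calA_N(f_1,\ldots,f_k)$ converges almost everywhere as $\min_jN_j\to\infty$. If every $T_i$ is totally ergodic, the limit is $\prod_i\int f_i\,d\mu$.
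\end{maintheorem}

The vectors with the same support and the same leading parts as $a$ form an open subset of a rational subspace. Hence $a$ is non-resonant whenever the numbers $\deg_aP_i$ are positive and distinct. This covers the first three of the following families.
\begin{enumerate}
\item One polynomial that involves every variable, or polynomials in one variable with distinct positive degrees.
\item Polynomials of distinct positive total degrees such that $P_i$ contains every power $n_j^{\deg P_i}$. A generic family with distinct degrees is of this kind, and so is $m+n,\ m^2+n^2,\ldots,\ m^k+n^k$.
\item The powers $P,P^2,\ldots,P^k$ of any polynomial that involves every variable.
\item Polynomials that have distinct positive degrees in each variable separately, if each $P_i$ contains the monomial $\prod_jn_j^{\deg_{n_j}P_i}$. Here $P_i^a$ depends only on the support of $a$, and a generic $w$ works. The pair $m^2n,\ mn^2$ is an example.
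\end{enumerate}

The second main result is quantitative. It says that the maximal function over all large boxes is small unless every $f_i$ has a nearly periodic component. Write
\[
\calE_i^{q,L}f=\EE_{h\in[L]}T_i^{qh}f .
\]
\begin{maintheorem}\label{thm:B}
Let $P_1,\ldots,P_k$ be non-resonant. There is $C>0$, depending only on the polynomials, such that in every system, for all $0<\delta\le1/2$, $L\in\NN$, $i\in[k]$ and all $1$-bounded $f_1,\ldots,f_k$,
\[
\Big\|\sup_{\min_jN_j\ge(L/\delta)^C}|\calA_N(f_1,\ldots,f_k)|\Big\|_{L^1}
\le\delta+\delta^{-C}\max_{q\le\delta^{-C}}\big\|\calE_i^{q,L}f_i\big\|_{L^2}.
\]
\end{maintheorem}

Let us describe the proof of Theorem \ref{thm:B}. We project each $f_i$ onto arcs around the fractions with denominators at most $K$. Then we enlarge the arcs and the set of fractions in turn, and show that each step costs a negative power of $K$. This division into minor arcs, a real part and an arithmetic part follows \cite{KMTao,KMPWW}. In several parameters each of the three needs a new argument.

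On the minor arcs we need a multilinear Weyl inequality for boxes of any shape. We prove it by covering the box with monomial curves. The tools are the box norm estimates of Kravitz, Kuca and Leng \cite{KKL} and the degree lowering method of Peluse and Prendiville \cite{Pel,PP}, with variable phases as in \cite{FK,KMPWW}.

In the real part the scales of different functions vary independently, so single scale estimates cannot be summed. We group the functions whose scales are tied together, and treat all the others as arbitrary weights, each invariant under a suitable dilation. Proposition \ref{prop:real} is a smoothing inequality that tolerates a supremum over such weights. It leaves a sum over one parameter.

In the arithmetic part we use a multilinear Rademacher--Menshov inequality. Two-parameter and bilinear inequalities of this type appear in \cite{KMTr,KMTao}. Ours is applied along jump times chosen locally, in the spirit of Bourgain's entropy argument \cite{B1}, so it handles infinitely many scales at once. The short sides of the box must be frozen here, which produces polynomials with large coefficients. We therefore also need an inverse theorem whose bounds do not depend on the coefficients.

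The proof uses non-resonance only in the directions that occur. Thus both theorems hold for arbitrary polynomials if $(\log N_j/\log\max_{j'}N_{j'})_j$ is confined to a compact set of non-resonant vectors. Resonant families, such as several linear forms, are not covered. Neither are averages in which one function is moved by several transformations.

\subsection{Notation}
We write $\NN_0=\NN\cup\{0\}$, $[L]=\NN\cap[1,L]$, $[N]=\prod_j[N_j]$, $|N|=\max_jN_j$, $Tf=f\circ T$ and $e(t)=\exp(2\pi\sqrt{-1}\,t)$. The symbol $\EE$ denotes an average, $\calC$ is complex conjugation, and $\|t\|$ is the distance from $t$ to $\ZZ$. Constants $c,C>0$, and those implied by $\lesssim$ and $O(\cdot)$, may change from line to line. They may depend on the polynomials and on fixed exponents, but never on the system or the functions. For real polynomials of bounded degree we use the standard sublevel set and van der Corput estimates, which decay like a power of the largest coefficient (the largest non-constant one for oscillatory integrals); see \cite{CCW}.

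\section{Polynomials on boxes}\label{sec:2}
Let $W(P,N)$ be the least power of two that is at least $\max\{N^\gamma:\gamma\in\supp P\}$, and put $W_i=W(P_i,N)$. For $w$ as in \eqref{eq:nr} and $0<\sigma<1$, the \emph{sector} $\calN(w,\sigma)$ is the set of $N$ such that
\begin{equation}\label{eq:sector}
N_j\ge|N|^\sigma\ \text{ if }w_j>0,\qquad
N^\gamma\le|N|^{-\sigma}W_i\ \text{ if }\gamma\in\supp P_i\setminus\supp P_i^w .
\end{equation}
If $a$ and $w$ satisfy \eqref{eq:nr}, then $a_j>0$ for these $j$, and $a\cdot\gamma<\deg_aP_i$ for these $\gamma$. The strict inequalities hold with a margin $\sigma$ near $a$. By compactness of $\{a\ge0:\max_ja_j=1\}$, finitely many sectors cover all $N$ with $|N|>1$.

From now on we fix one sector $\calN$. After doubling $w$ and reordering, the numbers $d_i=\deg_wP_i$ satisfy $2\le d_1<\cdots<d_k$. On $\calN$ we have $W_i\ge|N|^\sigma$. For $n,u\in\ZZ^r$ define a curve by
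\[
\Upsilon_{n,u}(\tau)_j=\begin{cases}n_j+u_j\tau^{w_j}&\text{if }w_j>0,\\ u_j&\text{if }w_j=0.\end{cases}
\]
Then
\begin{equation}\label{eq:curve}
P_i(\Upsilon_{n,u}(\tau))=P_i^w(u)\tau^{d_i}+\text{lower powers of }\tau .
\end{equation}

Let $d_0=\max_i\deg P_i$. Let $\calP$ be the finite set of non-zero integer polynomials of degree at most $d_0$ whose coefficients do not exceed, in modulus, the largest coefficient of the $P_i$. For $I\subseteq[r]$, a point $n_I\in\NN^I$ is \emph{regular} if no member of $\calP$ that involves only the variables in $I$ vanishes at it. Let $J=[r]\setminus I$. If $n$ is regular then so is $n_I$. If $n_I$ is regular and $P=\sum_\gamma c_\gamma(n_I)n_J^\gamma\in\calP$, then $c_\gamma(n_I)\ne0$ for each non-zero polynomial $c_\gamma$. Counting zeros of polynomials, we get
\begin{equation}\label{eq:freeze}
\EE_{n\in[N]}\reg(n)\Phi(n)=\EE_{n_I}\reg(n_I)\EE_{n_J}\Phi(n)+O\Big(\|\Phi\|_\infty\max_{j\in J}N_j^{-1}\Big).
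\end{equation}
On regular points the next two lemmas hold however short the sides are.

\begin{lemma}\label{lem:small}
There is $\kappa>0$ with the following property. Let $P\in\calP$ involve only the variables in $I$, and let $[N_I]$ be any box. The regular points with $|P(n_I)|\le\eta W(P,N_I)$ have density $O(\eta^\kappa)$ in this box. The regular points with $q\mid P(n_I)$ have density $O(q^{-\kappa})$.
\end{lemma}
\begin{proof}
We induct on the number of variables occurring in $P$. Constants are trivial. Let $n_j$ be the occurring variable with the longest side, and write $P=\sum_sa_sn_j^s$. At regular points $1\le|P|\lesssim N_j^{d_0}$. So the two sets are empty unless $N_j\gtrsim\eta^{-1/d_0}$ and $N_j\gtrsim q^{1/d_0}$, respectively.

Choose $s$ with $W(a_s,N_I)N_j^s\gtrsim W(P,N_I)$. By induction we may discard the points where $|a_s|\le\eta^{1/2}W(a_s,N_I)$. Elsewhere the first condition confines $n_j$ to $O(1)$ intervals of length $O(\eta^cN_j)$.

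For the second claim let $a_s$ be the leading coefficient. By induction and the divisor bound we may discard the points where $\gcd(a_s,q)>q^{1/2}$. If $x_0<\cdots<x_s$ are roots modulo $q$ in the variable $n_j$, then $q$ divides $a_s\prod_{b<b'}(x_{b'}-x_b)$. Hence $x_s-x_0\ge q^c$, and the claim follows.
\end{proof}

We use Weyl's inequality in the following form; see \cite[Theorem 8.6 and the erratum]{GT}. If $0<\eta\le1/2$, $\min_jN_j\ge\eta^{-C}$ and $|\EE_{n\in[N]}e(\sum_\gamma\alpha_\gamma n^\gamma)|\ge\eta$, then for some $q\le\eta^{-C}$
\begin{equation}\label{eq:weyl}
\|q\alpha_\gamma\|\le\eta^{-C}N^{-\gamma}\qquad\text{for all }\gamma\ne0 .
\end{equation}
Here $C$ depends only on the degree and the number of variables.

\begin{lemma}\label{lem:weyl}
If $N\in\calN$, $0<\eta\le1/2$ and $|\EE_{n\in[N]}\reg(n)e(\sum_i\theta_iP_i(n))|\ge\eta$, then each $\theta_i$ lies within $\eta^{-C}/W_i$ of a fraction with denominator at most $\eta^{-C}$.
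\end{lemma}
\begin{proof}
Let $I=\{j:N_j\le\eta^{-C'}\}$ with $C'$ large. If $w_j>0$ for some $j\in I$, then $W_i\le\eta^{-C}$ and there is nothing to prove. Otherwise use \eqref{eq:freeze} to fix a regular $n_I$ for which the average over $n_J$ has modulus at least $\eta/2$, and apply \eqref{eq:weyl}. The coefficients of $P_i(n_I,\cdot)$ are non-zero integers of size at most $\eta^{-C}$.

Let $\gamma_i$ be the $J$-part of an exponent in $\supp P_i$ that maximizes $N^\gamma$. Then $N_J^{\gamma_i}\ge\eta^CW_i$, and $w\cdot\gamma_i=d_i$ by \eqref{eq:sector}. So $\gamma_i$ does not occur in $P_{i'}(n_I,\cdot)$ for $i'<i$. If it occurs for some $i'>i$, then $W_{i'}\ge N_J^{\gamma_i}$. Thus \eqref{eq:weyl} for $\gamma_k,\ldots,\gamma_1$ gives the claim for $\theta_k,\ldots,\theta_1$ in turn.
\end{proof}

\section{Multilinear Rademacher--Menshov theorem}\label{sec:3}
For a sequence $(a_j)$ let
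\[
V^\rho(a_j:j)=\sup_j|a_j|+\sup_{j_0<j_1<\cdots}\Big(\sum_s|a_{j_{s+1}}-a_{j_s}|^\rho\Big)^{1/\rho}.
\]
The next proposition turns a single scale inverse theorem into a maximal one.

\begin{proposition}\label{prop:RM}
For every $\eps>0$ there are $\rho>2$ and an even $p$, depending only on $k$ and $\eps$, with the following property. Let $R\ge2$ be an integer and let $\calS(g)=\EE_\tau\prod_iT_i^{p_i(\tau)}g_i$, where $|p_i|\le R$. Let $(\calE_q)$ be a finite non-empty family of averages of powers $T_l^h$ with $|h|\le R$. Suppose that $\beta\ge1$ and that, in every system and for all $1$-bounded $g_i$,
\begin{equation}\label{eq:RMhyp}
\|\calS(g)\|_1\le\delta+\beta\sum_q\|\calE_qg_l\|_2 .
\end{equation}
If $|g_{i,j}|\le R$ and $\|V^\rho(g_{i,j}:j)\|_p\le1$ for all $i$, then
\[
\Big\|\sup_{j_1,\ldots,j_k}|\calS(g_{1,j_1},\ldots,g_{k,j_k})|\Big\|_1
\lesssim_{k,\eps}R^\eps\Big(\delta+\beta\sum_q\big(R^{-1}+\|V^\rho(\calE_qg_{l,j}:j)\|_2\big)\Big).
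\]
\end{proposition}
\begin{proof}
We may assume that the sequences are finite and that $\eps<1$. Put $\eta=\eps/(10k)$, $R_0=R^{k+2}$ and $V_i=V^\rho(g_{i,j}:j)$. Replace $X$ by its product with the rotation on $(\ZZ/R_0\ZZ)^k$. The new space is partitioned into \emph{tiles} $\{T^y(x,0):y\in[R_0]^k\}$. A point is \emph{interior} if its distance to the boundary of its tile exceeds $R$. A tile is \emph{good} if $V_i\le R^\eta$ on all of it, for all $i$. If $p$ is large, the non-interior points and the bad tiles have measure $O(R^{-k-1})$. They contribute $O(R^{-1})$ to the left-hand side.

Fix $i$ and a good tile. Let $j(1)$ be the first index. Let $j(s+1)$ be the first $j>j(s)$ such that $|g_{i,j}-g_{i,j(s)}|>R^{-k}$ somewhere on the tile. For $\rho\le3$ there are at most $1+R_0^kR^{3(k+1)}$ such times. Bound this number by $2^S$, with $S\lesssim\log R$. On the tile put $G_{i,0}=0$ and $G_{i,s}=g_{i,j(s)}$ for $1\le s\le2^S$, repeating the last term if necessary. On bad tiles put $G_{i,s}=0$.

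For a dyadic interval $I=(s,s']\subseteq(0,2^S]$ let $G_{i,I}=G_{i,s'}-G_{i,s}$. If $\rho$ is close enough to $2$, H\"older's inequality gives
\begin{equation}\label{eq:sq}
\Big(\sum_I|G_{i,I}|^2\Big)^{1/2}\lesssim(S+1)^{1/2}2^{S(1/2-1/\rho)}V_i\lesssim R^\eta V_i .
\end{equation}
In particular the left-hand side is $O(R^{2\eta})$ everywhere. At interior points the same argument bounds the square function of the $\calE_qG_{l,I}$ by $O(R^\eta)V^\rho(\calE_qg_{l,j}:j)$. At the other points this square function is $O(R^{2\eta})$.

Every $G_{i,s}$ is a sum of at most $S+1$ functions $G_{i,I}$. So at interior points of good tiles the supremum is at most
\[
O(R^{-1})+(S+1)^{k/2}\Big(\sum_{I_1,\ldots,I_k}|\calS(G_{1,I_1},\ldots,G_{k,I_k})|^2\Big)^{1/2}
\lesssim R^{-1}+R^\eta\,\EE_\pm|\calS(G_1^\pm,\ldots,G_k^\pm)|.
\]
Here $G_i^\pm=\sum_I\pm G_{i,I}$ with independent random signs, and we used Khintchine's inequality. By \eqref{eq:sq} and the subgaussian tail bound, truncating $G_i^\pm$ at height $R^{3\eta}$ changes it by less than any fixed power of $R^{-1}$ in every fixed moment. Apply \eqref{eq:RMhyp} to the normalized truncations and average over the signs. Since $\EE_\pm\|\calE_qG_l^\pm\|_2\lesssim R^{2\eta}(R^{-1}+\|V^\rho(\calE_qg_{l,j}:j)\|_2)$, the proof is complete.
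\end{proof}

We now define the sequences to which this will be applied. Let $\Sigma_K$ be the set of fractions in $\RR/\ZZ$ with denominator at most $K$. Fix a smooth even $\psi$ with $\mathbf 1_{[-1,1]}\le\psi\le\mathbf 1_{[-2,2]}$, and let $\widehat\phi=\psi$. For $\lambda\ge4$ and $b\in\RR$ put
\[
\Pi_i^\theta[\lambda,b]f=\sum_{h\in\ZZ}\frac1\lambda\phi\Big(\frac{h-b}\lambda\Big)e(-\theta h)T_i^hf,
\qquad \Pi_i^\Sigma=\sum_{\theta\in\Sigma}\Pi_i^\theta .
\]
The multiplier of $\Pi_i^\theta[\lambda,b]$ is the periodization of $\psi(\lambda(\xi-\theta))e(b(\xi-\theta))$. For $1$-bounded $f$ and $h\in\ZZ$,
\begin{equation}\label{eq:Pi}
|\Pi_i^\theta[\lambda,b]f|+\lambda|\partial_b\Pi_i^\theta[\lambda,b]f|\lesssim1,
\qquad T_i^h\Pi_i^\theta[\lambda,b]=e(\theta h)\Pi_i^\theta[\lambda,b+h].
\end{equation}

We need the Ionescu--Wainger theorem for canonical fractions, proved in \cite{KMPWW}. For every even $p$ and $\eps>0$ there is $C$ such that, if $K\ge2$ and $m$ is supported in $[-K^{-C},K^{-C}]$, then the multiplier norm of $\sum_{\theta\in\Sigma_K}m(\xi-\theta)$ on $\ell^p(\ZZ)$ is at most $CK^\eps$ times that of $m$ on $L^p(\RR)$. The following consequence is standard. Its division into small and large scales goes back to Lacey \cite{Lac}; see also \cite{KMTr,KMTao}.

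\begin{lemma}\label{lem:var}
For $\rho>2$, even $p$ and $\eps>0$ there is $C$ such that, for all $K\ge2$ and $\beta\in\RR$,
\[
\big\|V^\rho\big(\Pi_i^{\Sigma_K}[\lambda,\beta\lambda]f:\lambda\in2^\NN,\ \lambda\ge K^C\big)\big\|_p\lesssim K^\eps\log(2+|\beta|)\|f\|_p .
\]
\end{lemma}
\begin{proof}
By Calder\'on's transference principle we may work on $\ZZ$. For any signs, the multiplier $\sum_\lambda\pm\psi(\lambda\xi)(e(\beta\lambda\xi)-1)$ is $O(\log(2+|\beta|))$, and its kernel satisfies H\"ormander's condition with the same bound. The Ionescu--Wainger theorem and Khintchine's inequality control the corresponding square function. So we may take $\beta=0$.

Let $\lambda_0=2^{CK^2}$ with $C$ a large integer. The $2$-variation over $\lambda\le\lambda_0$ is dominated by the first term and $O(\log K)$ square functions of increments over disjoint intervals; see \cite{LL}. Each of these is bounded as above. For $\lambda\ge\lambda_0$ and $Q=K!$ we have
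\[
\Pi_i^{\Sigma_K}[\lambda,0]=\Big(\sum_{h\in\ZZ}\frac Q\lambda\phi\Big(\frac{Qh}\lambda\Big)T_i^{Qh}\Big)\Pi_i^{\Sigma_K}[\lambda_0/2,0].
\]
The first factor is a smooth ergodic average for $T_i^Q$. Its $\rho$-variation is bounded on $L^p$ by \cite{JKRW} and summation by parts.
\end{proof}

\section{Some inverse theorems}\label{sec:4}
In this section $0<\delta\le1/2$, and functions are $1$-bounded unless stated otherwise. For $h^0,h^1$ in a product of $s$ probability spaces and $\epsilon\in\{0,1\}^s$, write $h^\epsilon=(h_1^{\epsilon_1},\ldots,h_s^{\epsilon_s})$. If $\chi_j$ does not depend on $h_j$, then $s$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
\Big|\EE_h\Phi(h)\prod_{j=1}^s\chi_j(h)\Big|^{2^s}\le\EE_{h^0,h^1}\prod_\epsilon\calC^{|\epsilon|}\Phi(h^\epsilon).
\end{equation}
For probability measures $\nu_1,\ldots,\nu_s$ on a compact abelian group $G$, the \emph{box norm} is defined by
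\[
\|f\|_{\nu_1,\ldots,\nu_s}^{2^s}=\EE_{x\in G}\EE_{h_j^0,h_j^1\sim\nu_j}\prod_\epsilon\calC^{|\epsilon|}f(x+h_1^{\epsilon_1}+\cdots+h_s^{\epsilon_s}).
\]
It does not decrease when a measure is added, or when the Haar measure of a subgroup is replaced by that of a smaller subgroup. If $s\ge2$, the average with one pair $h_j^0,h_j^1$ fixed is non-negative. Hence
\begin{equation}\label{eq:dom}
\nu_j\le M\nu_j'\text{ for all }j\quad\Longrightarrow\quad\|f\|_{\nu_1,\ldots,\nu_s}^{2^s}\le M^{2s}\|f\|_{\nu_1',\ldots,\nu_s'}^{2^s}.
\end{equation}
The next two lemmas come from \cite{KKL}.

\begin{lemma}\label{lem:PET}
Let $d\ge2$, let $\pi_a(\tau)=\sum_{j=0}^d\beta_{a,j}\tau^j$ with $\beta_{a,j}\in G$ for $a\in[m]$, and put $\beta_{0,d}=0$. There is $C=C(d,d',m)$ such that, if $L\ge\delta^{-C}$ and
\[
\EE_{x\in G}\sup_{\varphi\in\RR[\tau],\ \deg\varphi\le d'}\Big|\EE_{\tau\in[L]}e(\varphi(\tau))\prod_af_a(x+\pi_a(\tau))\Big|\ge\delta,
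\]
then $\|f_1\|_{\nu_1,\ldots,\nu_s}\ge\delta^C$. Here the list $\nu_1,\ldots,\nu_s$ contains, for each $a\in\{0,2,\ldots,m\}$, $C$ copies of the law of $(\beta_{1,d}-\beta_{a,d})h$, with $h$ a uniform integer in $[-L^d,L^d]$.
\end{lemma}
\begin{proof}
By \cite[Theorem 1.6]{KKL}, if $\mathbf p_0=0,\mathbf p_1,\ldots,\mathbf p_\ell\in\ZZ^n[\tau]$ are fixed and $R$ is large, then the form $R^{-n}\sum_y\EE_{\tau\in[L]}\prod_ag_a(y+\mathbf p_a(\tau))$, for functions supported in $[R]^n$, is controlled with polynomial bounds by a box norm of $g_1$. Its directions are the leading coefficients of the $\mathbf p_1-\mathbf p_a$ times integers of modulus at most $L^{\deg(\mathbf p_1-\mathbf p_a)}$, each repeated a bounded number of times.

Choose $\varphi=\varphi_x$ measurably. By a Vandermonde argument there are polynomials $\varphi_{x,b}$ with $\varphi_x(\tau)=\sum_{b=0}^{d'}\varphi_{x,b}(y_*+b\tau)$ for all $y_*$. Pull all functions back to $\ZZ^{md}\times\ZZ$ by $x=x_0+\sum_{a}\sum_{j\ge1}y_{a,j}\beta_{a,j}$, absorbing the constants $\beta_{a,0}$ into translations. Apply the quoted theorem to the polynomials $\sum_{j\ge1}\tau^j\mathbf e_{a,j}$ and $b\tau\mathbf e_*$. As $d\ge2$, all the relevant differences have degree $d$. Finally, average over $x_0\in G$ and let $R\to\infty$.
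\end{proof}

\begin{lemma}[{\cite[Section 6]{KKL}}]\label{lem:conc}
Let $s\in\NN$ and let $m$ be a power of two. There are $t,C$ with the following property. Let $(\nu_u)$ be a finite family of uniform measures on symmetric multisets in a finite abelian group. If $\EE_u\|f\|_{\nu_u,\ldots,\nu_u}\ge\delta$, with $s$ copies, then the average over $u_1,\ldots,u_t$ of the box norm of $f$ with respect to the measures
\[
\nu_{u_{j_1}}*\cdots*\nu_{u_{j_m}},\qquad1\le j_1<\cdots<j_m\le t,
\]
each taken $s$ times, is at least $\delta^C$.
\end{lemma}

We need three inverse theorems, so we carry out the degree lowering once, in the following setting. Let $G=G_1\times\cdots\times G_k$, where the $G_i$ are finite cyclic groups or circles, viewed as subgroups of $G$. Let $\Omega$ be a probability space with maps $p_i:\Omega\to G_i$, and let $D\in\NN$. Let $\calW$ be a class of $1$-bounded functions on $\Omega$ that contains the constants of modulus at most one and is closed under products and conjugation.

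For each \emph{level} $A\in\NN$ we are given symmetric sets $\frM_i(A)\subseteq\widehat{G_i}$ and a finite partition $\calB_A$ of $\Omega$. On its atoms every $p_i$ is constant modulo $D^AG_i$. As $A$ grows, the sets increase and the partitions are refined. For $S\subseteq[k]$ and $\Theta\subseteq\prod_{i\notin S}\widehat{G_i}$ put
\[
\Lambda_A^S(f;\Theta)=\EE_{x\in G}\,\EE_{\Omega'\in\calB_A}\sup_{\chi\in\calW,\ \theta\in\Theta}
\Big|\EE_{\omega\in\Omega'}\chi(\omega)\prod_{i\in S}f_i(x+p_i(\omega))\prod_{i\notin S}\theta_i(p_i(\omega))\Big|,
\]
where atoms are weighted by their measure. This quantity is non-decreasing in $A$. We omit $\Theta$ when it is the whole product. Let $\|f\|_{l,s,A}$ be the box norm with $s$ copies of the Haar measure of $D^AG_l$. Given a function $A\mapsto A^+>A$, consider the following conditions.
\begin{itemize}
\item[(H1)] If $l=\max S$ and $\Lambda_A^S(f)\ge\delta^A$, then $\|f_l\|_{l,A^+,A^+}\ge\delta^{A^+}$.
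\item[(H2)] If $|\EE_{\Omega'}\chi\prod_{i=1}^k\theta_i(p_i)|\ge\delta^A$ for some $\Omega'\in\calB_A$ and $\chi\in\calW$, then $\theta_i\in\frM_i(A^+)$ for all $i$.
\item[(H3)] The members of $\frM_i(A)$ have at most $\delta^{-A^+}$ distinct restrictions to $D^AG_i$.
\end{itemize}

\begin{proposition}\label{prop:DL}
There is $A_*$, depending only on $k$ and the function $A\mapsto A^+$, with the following property. Suppose that \textup{(H1)--(H3)} hold for all $A\le A_*$, and that $\Lambda_2^{[k]}(f)\ge\delta^2$. Let $i\in[k]$.
\begin{enumerate}
\item[(i)] If $D=1$ and $f_i=\nu*g$, where $|g|\le1$ and $\nu$ is a real measure on $G_i$ of total variation at most one, then $|\widehat\nu(\theta)|\ge\delta^{A_*}$ for some $\theta\in\frM_i(A_*)$.
\item[(ii)] If $\calW$ consists of constants, then the part of $f_i$ whose $i$-th frequency lies in $\frM_i(A_*)$ has $L^2$ norm at least $\delta^{A_*}$.
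\end{enumerate}
\end{proposition}
\begin{proof}
We call a quantity \emph{large} if it is at least $\delta^{O(1)}$. All levels below are $O(1)$. These constants depend only on $k$, on $A\mapsto A^+$, and on the constants already introduced. We prove two statements by induction on $|S|$.
\begin{itemize}
\item[(R)] If $l=\max S$ and $\Lambda_A^S(f;\Theta)$ is large, then $\Lambda_{A'}^{S\setminus\{l\}}(f;\Theta\times\widehat{G_l})$ is large for some $A'$.
\item[(M)] If $\Lambda_A^S(f;\Theta)$ is large, then $\Theta$ meets $\prod_{i\notin S}\frM_i(A')$ for some $A'$.
\end{itemize}
For $S=\emptyset$, (M) is (H2). In general (M) follows from (R) and induction.

To prove (R), choose near-maximizers $\chi,\theta$ for each $x$ and $\Omega'$, with the sign absorbed in $\chi$. Let $b(x,\omega)=\chi(\omega)\prod_{i\notin S}\theta_i(p_i(\omega))$. Define the \emph{dual function} $F=\EE_\omega F_\omega$ by
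\[
F_\omega(x+p_l(\omega))=b(x,\omega)\prod_{i\in S\setminus\{l\}}f_i(x+p_i(\omega)).
\]
Then $\EE_xf_lF$ is large, and hence so is $\EE_x\overline FF$. Thus the form remains large when $f_l$ is replaced by $\overline F$. By (H1), some norm $\|F\|_{l,s,A_1}$ is large.

Suppose that $\|F\|_{l,s+2,A_1}$ is large, with $s\ge1$ and $A_1\ge A$. We show that $\|F\|_{l,s+1,A_2}$ is large for some $A_2$. Put $H=D^{A_1}G_l$, and let $y$ run over representatives of $G/H$. For $h\in H^s$ put $\Delta_hF(x)=\prod_\epsilon\calC^{s-|\epsilon|}F(x+\epsilon\cdot h)$. By the inverse theorem for the $U^2$ norm there are $\theta_{y,h}\in\widehat{G_l}$ such that
\begin{equation}\label{eq:U2}
\big|\EE_{z\in H}\Delta_hF(y+z)\theta_{y,h}(z)\big|
\end{equation}
is large on a set $\mathcal H$ of pairs $(y,h)$ of large measure. In \eqref{eq:U2} expand only the factor $F(y+z+h_1+\cdots+h_s)$. Every other factor of $\Delta_hF$ omits some $h_j$. Applying \eqref{eq:CS} in $h$, for fixed $y,z,\omega$, we find that
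\begin{equation}\label{eq:inter}
\EE_{y,h^0,h^1}\prod_\epsilon\mathbf 1_{\mathcal H}(y,h^\epsilon)\,
\Big|\EE_{z,\omega}\,\partial\theta(z)\prod_\epsilon\calC^{|\epsilon|}F_\omega\Big(y+z+\sum_jh_j^{\epsilon_j}\Big)\Big|
\end{equation}
is large, where $\partial\theta=\prod_\epsilon\calC^{|\epsilon|}\theta_{y,h^\epsilon}$.

Fix $h^0,h^1$, remove the modulus by a factor depending on $y$, and substitute $y+z=x+p_l(\omega)$. On an atom of $\calB_{A_1}$ the coset $y$ depends only on $x$, and $\partial\theta(z)$ is a constant multiple of $\partial\theta(p_l(\omega))$. So the contribution of those $y$ with $\partial\theta\notin\frM_l(A_2)$ is at most
\[
\Lambda_{A_1}^{S\setminus\{l\}}\big(f';\{\theta:\theta_l\notin\frM_l(A_2)\}\big),
\]
where $f_i'$ is a product of translates of $f_i$ and $\overline{f_i}$. By (M) for $S\setminus\{l\}$, we can choose $A_2\ge A_1$ so that this is less than half of \eqref{eq:inter}.

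Put $H'=D^{A_2}G_l$. By (H3) and the pigeonhole principle we may fix the restriction of $\partial\theta$ to $H'$, and then $h^1$. Solving for $\theta_{y,h^0}$, we see that on a large subset of $\mathcal H$ the character $\theta_{y,h}$ agrees on $H'$ with a product $\theta'_{y,h}$ of characters, each independent of some $h_j$. There the square of \eqref{eq:U2} is at most
\[
\EE_{z\in H}\big|\EE_{z'\in H'}\Delta_hF(y+z+z')\theta'_{y,h}(z')\big|^2
=\EE_{z\in H,\,h_0\in H'}\Delta_{(h_0,h)}F(y+z)\theta'_{y,h}(h_0).
\]
This is non-negative, so its average over all $y,h$ is large. By \eqref{eq:CS} in $(h_0,h)$ and monotonicity of box norms, $\|F\|_{l,s+1,A_2}$ is large.

After iterating, $\|F\|_{l,2,A'}$ is large. So $F$ correlates with a function of the form $c(y)\theta_y(z)$, $z\in D^{A'}G_l$. Expanding $F$ and substituting as above gives (R).

For (i), apply (R) with $l=k,\ldots,i+1$. For $l=i$ we have $\EE_xf_lF=\EE_xgF'$, where $F'=\int F(\cdot+t)\,d\nu(t)$. Hence $\EE_x(\nu*\overline{F'})F=\|F'\|_2^2$ is large. By (H1) and Minkowski's inequality, $F'$ has a large box norm. The argument above applies to $F'$, since in \eqref{eq:inter} the extra translation by $t$ is absorbed by $z\in G_l$. Thus for a large set of $y$ some Fourier coefficient of $F'(y+\cdot)$ is large. At that frequency both $\widehat\nu$ and the coefficient of $F(y+\cdot)$ are large. So (R) holds with $\widehat{G_l}$ replaced by a set on which $|\widehat\nu|$ is large, and (M) gives (i).

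For (ii), we show by induction on $|S|$ that a large $\Lambda_A^S(f)$ gives the conclusion for every $i\in S$. Let $S=\{i\}$. By (M) we may restrict the other characters to sets $\frM_j(A')$. On an atom of $\calB_{A'}$ only their restrictions to $D^{A'}G_j$ matter, so by (H3) we may fix them. Plancherel's theorem and (H2) then give the claim.

Let $|S|\ge2$. If $i\ne\max S$, use (R) and induction. If $i=\max S$, take another $j\in S$ and form the dual function in the $j$-th slot. By the case just treated, it has large mass on some $\frM_j(A')$. By (H3) it correlates with a function $c(y)\theta(z)$, $z\in D^{A'}G_j$. Therefore $\Lambda_{A'}^{S\setminus\{j\}}(f)$ is large, and induction applies.
\end{proof}

Let $\calA_N^*(g)=\EE_{n\in[N]}\reg(n)\prod_iT_i^{P_i(n)}g_i$.

\begin{proposition}\label{prop:int}
There are integers $A,A'$ such that the following hold in every system, for every $i$.
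\begin{enumerate}
\item[(a)] If $N\in\calN$, $|N|\ge\delta^{-A}$ and $1\le L\le\delta^AW_i$, then
\[
\|\calA_N^*(g)\|_1\le\delta+\delta^{-A}\max_{q\le\delta^{-A}}\|\calE_i^{q,L}g_i\|_2 .
\]
\item[(b)] Let $p_1,\ldots,p_k\in\ZZ[\tau]$ have degrees $d_1,\ldots,d_k$, leading coefficients $c_1,\ldots,c_k$, and all coefficients at most $Y$ in modulus. Put $D=|c_1\cdots c_k|$. If $L_0\ge(YL/\delta)^{A'}$, then
\[
\Big\|\EE_{\tau\in[L_0]}\prod_jT_j^{p_j(\tau)}g_j\Big\|_1\le\delta+\delta^{-A}\max_{q\le\delta^{-A}}\|\calE_i^{qD^A,L}g_i\|_2 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that the left-hand side exceeds $\delta$. We use Proposition \ref{prop:DL}(ii) with $G_i=\ZZ/R_i\ZZ$. At level $A_1$, let $\frM_i(A_1)$ consist of the frequencies within $\delta^{-A_1}/R_i$ of $(qD^{A_1})^{-1}\ZZ$ for some $q\le\delta^{-A_1}$. Then (H3) holds if $D^{A_1}$ divides $R_i$.

In case (a) let $\Omega$ be the set of regular points of $[N]$. It has density at least $\delta$. Take $p_i=P_i$, $D=1$, trivial partitions and $R_i=\lceil CW_i/\delta\rceil$. Lemma \ref{lem:weyl} gives (H2).

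To check (H1) at level $A_1$, put $\eta=\delta^{A_1+C}$ and $L_1=\lfloor|N|^{\sigma/(2\max_jw_j)}\rfloor$. Let $U_j=\eta N_jL_1^{-w_j}$ if $w_j>0$, and $U_j=N_j$ otherwise. By \eqref{eq:freeze}, for $1$-bounded $\Phi$,
\[
\EE_{n\in[N]}\reg(n)\Phi(n)=\EE_{u\in[U]}\reg(u)\EE_{n\in[N]}\EE_{\tau\in[L_1]}\Phi(\Upsilon_{n,u}(\tau))+O(\eta).
\]
By \eqref{eq:curve} and Lemma \ref{lem:PET}, $\|f_l\|_{\nu_u,\ldots,\nu_u}$ is large for a large set of regular $u$. Here $\nu_u$ is the law in $G_l$ of $P_l^w(u)h$, with $|h|\le L_1^{d_l}$.

Put $\Psi(\xi)=\EE_u\reg(u)|\widehat{\nu_u}(\xi)|$. If $\Psi(\xi)\ge\eta'$, where $\eta'\le1/2$, then $\EE_{u,h,h'}\reg(u)e(\xi P_l^w(u)(h-h'))\ge\eta'^2$. Freeze the short sides of $U$ and apply \eqref{eq:weyl}, as in Lemma \ref{lem:weyl}. By \eqref{eq:sector} we have $L_1^{d_l}W(P_l^w,U)\gtrsim\eta^{d_0}W_l$. So $\xi$ lies within $\eta'^{-C}\eta^{-d_0}/W_l$ of a fraction with denominator at most $\eta'^{-C}$. (This is trivial if $L_1$ is too small for \eqref{eq:weyl}.) Hence
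\[
\#\{\xi\in\widehat{G_l}:\Psi(\xi)\ge\eta'\}\le\delta^{-O(1)}\eta'^{-C},
\]
and $\sum_\xi\Psi(\xi)^m\le\delta^{-O(1)}$ for a fixed power of two $m$. The density of $\nu_{u_1}*\cdots*\nu_{u_m}$ on $G_l$ is at most $\sum_\xi\prod_j|\widehat{\nu_{u_j}}(\xi)|$. So by Markov's inequality we may assume that all the measures in Lemma \ref{lem:conc} have density at most $\delta^{-O(1)}$. Now \eqref{eq:dom} gives (H1).

In case (b) let $\Omega=[L_0]$, and let $\calB_{A_1}$ be the partition into classes modulo $D^{A_1}$. Let $R_i$ be a multiple of $D^{A_*d_k+1}$ comparable to $C|c_i|L_0^{d_i}/\delta$. On a class write $\tau=\tau_0+D^{A_1}\tau'$, so that $p_i$ has leading coefficient $c_iD^{A_1d_i}$ in $\tau'$. The measure given by Lemma \ref{lem:PET} has density $O(1/\delta)$ on the subgroup $c_lD^{A_1d_l}G_l$. This subgroup contains $D^{A_1d_l+1}G_l$, and (H1) follows.

For (H2), the coefficient of $\tau'^{d_i}$ in $\sum_j\theta_jp_j$ is $c_iD^{A_1d_i}\theta_i+\sum_{j>i}b_{ij}\theta_j$, with integers $|b_{ij}|\le(2Y)^{O(1)}$. Suppose that each $\theta_j$ with $j>i$ lies in $\frM_j(O(1))$. The error in its rational approximation, multiplied by $b_{ij}$, is at most $L_0^{-d_i}$. Thus \eqref{eq:weyl} puts $\theta_i$ in $\frM_i(O(1))$. None of these levels depends on $Y$.

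Finally, in both cases, for $x\in X$ regard $y\mapsto g_j(T^yx)$, $y\in\prod_i[R_i]$, as a function on $G$. If $C$ is large, wrapping around affects a proportion at most $\delta/4$ of the $y$. So Proposition \ref{prop:DL} applies for a set of $x$ of measure at least $\delta/4$. By the pigeonhole principle one $q\le\delta^{-A_*}$ accounts for a large mass, for a large set of $x$. On the corresponding frequencies the multiplier of $\calE_i^{qD^A,L}$ has modulus at least $1/2$. Choose $A$, and then $A'$, so large that the proportion $qD^AL/R_i$ affected by wrapping around is negligible. Integrating in $x$ gives $\|\calE_i^{qD^A,L}g_i\|_2\ge\delta^A$, as required.
\end{proof}

The third inverse theorem is a smoothing inequality on $\RR^k$. Let $m\ge2$. Let $\calW$ be the class of products $\chi_1\cdots\chi_m$ of $1$-bounded measurable functions on $[1,2]^m$, with $\chi_j$ independent of $s_j$. Put
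\[
\calT(f)(x)=\sup_{\chi\in\calW}\Big|\int_{[1,2]^m}\chi(s)\prod_{i=1}^kf_i\big(x+(s_1\cdots s_m)^{d_i}\mathbf e_i\big)\,ds\Big| .
\]

\begin{proposition}\label{prop:real}
Let $f_i\in L^{2k}(\RR^k)$ and $\Xi\ge1$. If, for some $l$, $\widehat{f_l}$ vanishes on $\{|\xi_l|<\Xi\}$, then
\[
\|\calT(f)\|_{L^2(\RR^k)}\lesssim\Xi^{-c}\prod_i\|f_i\|_{L^{2k}(\RR^k)} .
\]
\end{proposition}
\begin{proof}
We use Proposition \ref{prop:DL}(i) on circles $G_i$ of a large fixed length. Take $\Omega=[1,2]^m$, $p_i(s)=(s_1\cdots s_m)^{d_i}$, $D=1$, trivial partitions and $\frM_i(A)=\{|\theta|\le\delta^{-A}\}$. Then (H3) is clear. In (H2), inequality \eqref{eq:CS} removes $\chi$ and leaves the phase $\sum_i\theta_i\prod_j((s_j^0)^{d_i}-(s_j^1)^{d_i})$. Each $\theta_i$ is one of its coefficients, so van der Corput's estimate gives (H2).

In (H1), remove $\chi$ by \eqref{eq:CS} and write $s_1^0=t$, $s_1^1=\lambda t$. The Jacobian $t$ is a multiple of an average of indicators of intervals. Fixing all variables except $t$, we find an interval $I$ and numbers $\lambda_\epsilon\simeq1$ such that
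\[
\EE_x\sup_{\deg\varphi\le d_k}\Big|\int_Ie(\varphi(t))\prod_{\epsilon\in\{0,1\}^m}\prod_{i\in S}\calC^{|\epsilon|}f_i\big(x+(\lambda_\epsilon t)^{d_i}\mathbf e_i\big)\,dt\Big|
\]
is large. The $\lambda_\epsilon$ are distinct monomials in the fixed variables, so we may also arrange that their differences are large. Write the integral as an average of sums over progressions of step $|I|/L$, apply Lemma \ref{lem:PET}, and let $L\to\infty$. The measures converge weakly to uniform measures on intervals of large length, wrapped around $G_l$. Box norms are continuous under such limits, so \eqref{eq:dom} gives (H1).

Let $\nu_0$ be the uniform measure on $[0,\Xi^{-1/2}]\mathbf e_l$, and let $\nu$ be half the difference between the unit mass at $0$ and $\nu_0$. Then $|\widehat\nu(\theta)|\lesssim|\theta|\Xi^{-1/2}$. Proposition \ref{prop:DL}(i) therefore gives, for each unit cube $E$ and arbitrary bounded functions,
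\begin{equation}\label{eq:inf}
\|\calT(f_1,\ldots,\nu*f_l,\ldots,f_k)\|_{L^2(E)}\lesssim\Xi^{-c}\prod_i\|f_i\|_\infty .
\end{equation}
Let $E^*$ be a large fixed dilate of $E$. The $p_i$ have bounded densities. So on $E$ the function $\calT(f)$ is dominated by the product of the norms $\|f_i\mathbf 1_{E^*}\|_{L^k(dx_i)}$, the $i$-th of which does not depend on $x_i$. The Loomis--Whitney inequality (not needed if $k=1$) yields
\begin{equation}\label{eq:LW}
\|\calT(f)\|_{L^2(E)}\lesssim\prod_i\|f_i\|_{L^{2k-1}(E^*)} .
\end{equation}
Linearize the supremum and interpolate. This gives \eqref{eq:inf} with $L^{2k}(E^*)$ norms and a smaller $c$. Next, $f_l=2\nu*f_l+\nu_0*f_l$. By the assumption, $f_l=\partial_lg$ with $\|g\|_{2k}\lesssim\Xi^{-1}\|f_l\|_{2k}$. Hence $\|\nu_0*f_l\|_{2k}\lesssim\Xi^{-1/2}\|f_l\|_{2k}$, and we use \eqref{eq:LW} for this term. Summing over $E$ by H\"older's inequality finishes the proof.
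\end{proof}

The inequality is invariant under non-zero dilations of the separate coordinates. By Fubini's theorem and H\"older's inequality it also holds on $\RR^k$ for a subfamily $(f_i)_{i\in S}$ containing $f_l$, with the exponent $2|S|$.

\section{Multi-parameter maximal inverse theorem}\label{sec:5}
Fix $1$-bounded $f_1,\ldots,f_k$ and $\alpha\in[1,2]^r$. Let $\calN_\alpha$ be the set of $N\in\calN$ with $N_j\in\alpha_j2^{\NN_0}$ for all $j$. For $K,M\in2^\NN$ put
\[
\calA_N^{K,M}=\calA_N^*\big(\Pi_1^{\Sigma_K}[W_1/M,0]f_1,\ldots,\Pi_k^{\Sigma_K}[W_k/M,0]f_k\big).
\]

\begin{proposition}\label{prop:main}
There are $B\in\NN$ and $C_1,c>0$, independent of $\alpha$, such that for $K\in2^\NN$, $M=K^B$ and $M'=(2K)^B$,
\begin{align}
\sup_N\big\|\calA_N^*(f)-\calA_N^{K,M}\big\|_1&\lesssim K^{-c},\label{eq:minor}\\
\Big\|\sup_N\big|\calA_N^{K,M'}-\calA_N^{K,M}\big|\Big\|_1&\lesssim K^{-c},\label{eq:real}\\
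\Big\|\sup_N\big|\calA_N^{2K,M'}-\calA_N^{K,M'}\big|\Big\|_1&\lesssim K^{-c}.\label{eq:arith}
\end{align}
The suprema are over $N\in\calN_\alpha$ with $|N|\ge K^{C_1}$, and the implied constants do not depend on $\alpha$.
\end{proposition}
\begin{proof}
We may assume that $K$ is large. We choose $B$ in the real part and $C_1$ last. Since $W_i\ge K^{\sigma C_1}$, we may assume that $W_i$ exceeds any given power of $K$. By telescoping, each difference is a sum of $k$ terms $\calA_N^*(g_1,\ldots,g_k)$ in which one function $g_l$ carries the difference. We treat one such term.

\medskip\noindent
{\bf The minor arcs.}
Here $g_l=f_l-\Pi_l^{\Sigma_K}[W_l/M,0]f_l$. We have $|g_i|\lesssim K^2$, and $\|g_i\|_p\lesssim K^\eps$ by Lemma \ref{lem:var}. Truncating $g_i$ at height $K^{2\eps}$ changes it on a set of measure $O(K^{-\eps p})$. Apply Proposition \ref{prop:int}(a) to the truncations, with $\delta=K^{-1/(4A)}$ and $L=\lfloor\delta^AW_l\rfloor$. For $q\le K$ we have $\|q\xi\|\ge M/W_l$ on the spectrum of $g_l$. Hence $\|\calE_l^{q,L}g_l\|_2\lesssim W_l/(LM)\lesssim K^{-3/4}$. For large $p$ we obtain
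\[
\|\calA_N^*(g)\|_1\lesssim K^{2k\eps}\big(K^{-1/(4A)}+K^{-1/2}\big).
\]
A small $\eps$ gives \eqref{eq:minor}.

\medskip\noindent
{\bf Types of boxes.}
In the other two estimates $g_i=\sum_{\theta\in\Sigma^i}g_i^\theta(0)$ with $\Sigma^i\subseteq\Sigma_{2K}$. Here $g_i^\theta(b)$ is $\Pi_i^\theta[W_i/M,b]f_i$, or $\Pi_i^\theta[W_i/M',b]f_i$, or their difference.

Put $B_1=B+3k+1$, $J=\{j:N_j>K^{B_1}\}$ and $I=[r]\setminus J$. By \eqref{eq:sector}, $w$ is supported in $J$. Write $P_i=\sum_\gamma c_{i,\gamma}(n_I)n_J^\gamma$, keeping only the non-zero polynomials $c_{i,\gamma}$. Set
\[
z_{i,\gamma}=N_J^\gamma/W_i,\qquad\Gamma_i=\{\gamma:z_{i,\gamma}\ge K^{-(d_0+1)B_1}\},\qquad
Q_i(t)=\sum_{\gamma\in\Gamma_i}c_{i,\gamma}(n_I)z_{i,\gamma}t^\gamma .
\]
The \emph{type} of $N$ consists of $J$, $N_I$, the sets $\Gamma_i$ and the numbers $z_{i,\gamma}$ with $\gamma\in\Gamma_i$. There are $O((\log K)^C)$ types, so it suffices to take the supremum within one type. There $Q_i$ depends on $n_I$ but not on $N$.

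The coefficients of $Q_i$ are $O(1)$, and on $[0,1]^J$ we have $P_i(n_I,N_Jt)=W_iQ_i(t)+O(K^{-B_1}W_i)$. The $J$-part $\gamma$ of a largest monomial of $P_i$ lies in $\Gamma_i$ and satisfies
\begin{equation}\label{eq:top}
z_{i,\gamma}W(c_{i,\gamma},N_I)\ge1/2 .
\end{equation}
By \eqref{eq:sector}, $w\cdot\gamma=d_i$ for every $\gamma\in\Gamma_i$.

For $\theta\in\prod_i\Sigma^i$, the function $e(\sum_i\theta_iP_i(n))$ has a period at most $(2K)^k$. Let $\mathfrak G(\theta,n_I)$ be its mean in $n_J$. By \eqref{eq:Pi}, the derivative of $g_i^{\theta_i}(P_i(n))$ in $n_j$ is $O(M/N_j)$. There are $O(K^{2k})$ tuples $\theta$. Using \eqref{eq:freeze} and splitting $n_J$ into residue classes, we obtain the pointwise formula
\begin{equation}\label{eq:factor}
\calA_N^*(g)=\EE_{n_I}\reg(n_I)\sum_\theta\mathfrak G(\theta,n_I)\int_{[0,1]^J}\prod_ig_i^{\theta_i}(W_iQ_i(t))\,dt+O(K^{-1}).
\end{equation}

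\medskip\noindent
{\bf The real part.}
Fix $\theta$, and let $\Phi_N(t)$ be the integrand in \eqref{eq:factor}. We show that
\begin{equation}\label{eq:goal}
\EE_{n_I}\reg(n_I)\Big\|\sup_N\Big|\int\Phi_N(t)\,dt\Big|\Big\|_1\lesssim M^{-c},
\end{equation}
with $c>0$ independent of $B$. Then \eqref{eq:real} follows on choosing $cB\ge2k+1$.

Let $V$ be the space of $v\in\RR^J$ for which $v\cdot\gamma$ is constant on each $\Gamma_i$, and call this constant $\ell_i(v)$. Then $w\in V$ and $\ell_i(w)=d_i$. Put
\[
S=\{i:\ell_i/d_i=\ell_l/d_l\text{ on }V\}.
\]
If $N,N'$ have the same type, then $v=\log N_J'-\log N_J$ lies in $V$, and $\log(W_i'/W_i)=\ell_i(v)$. So for $i\in S$ the scale $W_i$ is an injective function of $W_l$.

For $i\notin S$ the forms $\ell_i,\ell_l$ are linearly independent. Choose $v_i\in V$ with $\ell_i(v_i)=0$ and $\ell_l(v_i)=d_l$. Let $m=k+1$, and put $v_i=w$ for $i\in S\cup\{m\}$. These vectors depend only on $J$ and the $\Gamma_i$, so they range over a finite set. Define $(s\circ t)_j=t_j\prod_{a=1}^ms_a^{v_{a,j}}$. Then $Q_i(s\circ t)=Q_i(t)\prod_as_a^{\ell_i(v_a)}$. This equals $(s_1\cdots s_m)^{d_i}Q_i(t)$ if $i\in S$, and it does not depend on $s_i$ if $i\notin S$. For $0<\eta<1$,
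\[
\Big|\int\Phi_N(t)\,dt\Big|\le O(\eta)+\int\big|\EE_{s\in[1,1+\eta]^m}\Phi_N(s\circ t)\big|\,dt .
\]

Put $\tilde g_l=g_l^{\theta_l}$. For $i\in S\setminus\{l\}$ put $\tilde g_i(b)=g_i^{\theta_i}(b)-\Pi_i^{\theta_i}[MW_i,b]f_i$. By \eqref{eq:Pi}, the subtracted term varies by $O(1/M)$ on $|b|\lesssim W_i$. The factors with $i\notin S$ and the indicator of $[1,1+\eta]^m$ form a bounded multiple of a weight in $\calW$. Therefore
\begin{equation}\label{eq:Z}
\big|\EE_s\Phi_N(s\circ t)\big|\lesssim M^{-1}+\eta^{-m}\sum_{l\in S'\subseteq S}Z_{S',W_l},
\end{equation}
where
\[
Z_{S',W_l}=\sup_{\chi\in\calW}\Big|\int_{[1,2]^m}\chi(s)\prod_{i\in S'}\tilde g_i\big(W_iQ_i(t)(s_1\cdots s_m)^{d_i}\big)\,ds\Big| .
\]
This depends on $N$ only through $W_l$.

By \eqref{eq:top} and Lemma \ref{lem:small}, $Q_l$ has a coefficient of modulus at least $M^{-1/4}$, except for a set of regular $n_I$ of density $O(M^{-c})$. No $Q_i$ vanishes identically when $n_I$ is regular. So, at a cost $O(M^{-c})$ in \eqref{eq:goal}, we may consider only those $(n_I,t)$ with $|Q_l(t)|\ge M^{-1/2}$ and $Q_i(t)\ne0$ for all $i$.

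Fix such a pair and a finite set of scales. For $x\in X$ and large $R$ define, on $\RR^k$,
\[
F_i(y)=e(-\theta_i\lfloor y_i\rfloor)f_i(T^{\lfloor y\rfloor}x)\mathbf 1_{[-2R,2R]^k}(y).
\]
Each $\tilde g_i(b)$ has the form $(\Pi_i^{\theta_i}[\lambda,b]-\Pi_i^{\theta_i}[\lambda',b])f_i$. Let $F_{i,W_i}$ be obtained from $F_i$ by the multiplier $\psi(\lambda\xi_i)-\psi(\lambda'\xi_i)$. For $y\in[-R,R]^k$ and $|b|\lesssim W_i$, comparison of the sum with the integral gives
\[
F_{i,W_i}(y+b\mathbf e_i)=e(-\theta_i\lfloor y_i\rfloor)\,\tilde g_i(b)(T^{\lfloor y\rfloor}x)+O(M/W_i).
\]
The multiplier is supported where $M^{-1}\le W_i|\xi_i|\le2M'$, and $|F_{i,W_i}|\lesssim1$. Hence, by Plancherel's theorem,
\[
\sum_{W_i}\|F_{i,W_i}\|_{2|S'|}^{2|S'|}\lesssim\sum_{W_i}\|F_{i,W_i}\|_2^2\lesssim R^k\log M .
\]
For $i=l$ the multiplier vanishes where $W_l|\xi_l|\le M$. After dilating the $i$-th coordinate by $W_iQ_i(t)$, Proposition \ref{prop:real} applies with $\Xi=M^{1/2}$. Bound the supremum over $W_l$ by a square sum, and use H\"older's inequality together with the injectivity of $W_l\mapsto W_i$. Dividing by $R^k$ and integrating in $x$, we get
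\[
\Big\|\sup_{W_l}Z_{S',W_l}\Big\|_{L^2(X)}^2\lesssim M^{-c}\log M .
\]
Taking for $\eta$ a small negative power of $M$ in \eqref{eq:Z} proves \eqref{eq:goal}.

\medskip\noindent
{\bf The arithmetic part.}
Now $\Sigma^l=\Sigma_{2K}\setminus\Sigma_K$. We first realize $\mathfrak G$ by averages of one small scale. Let $U_j=N_j$ for $j\in I$ and $U_j=K^{B_1}$ for $j\in J$. For $n,u\in[U]$ put
\[
p_i(\tau)=P_i(\Upsilon_{n,u}(\tau)),\qquad\calS_{n,u}(g)=\EE_{\tau\in[L_0]}\prod_iT_i^{p_i(\tau)}g_i .
\]
Here $L_0$ is a fixed power of $K$, so large that Proposition \ref{prop:int}(b) applies for regular $u$, with $L=K^2$ and any $\delta\in[1/K,1/2]$. By \eqref{eq:curve}, $D=D(u)=\prod_i|P_i^w(u)|$.

For fixed $\tau$ and $u_I$, the $I$-part of $\Upsilon_{n,u}(\tau)$ is $u_I$. Its $J$-part is equidistributed modulo any integer up to $(2K)^k$, with error $O(K^{k-B_1})$. So the average of $e(\sum_i\theta_ip_i(\tau))$ over $n,u_J,\tau$ equals $\mathfrak G(\theta,u_I)$ up to this error. By \eqref{eq:Pi},
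\[
e(\theta_ip_i)g_i^{\theta_i}(b)=T_i^{p_i}g_i^{\theta_i}(b)+O(|p_i|M/W_i).
\]
Therefore \eqref{eq:factor} becomes
\[
\calA_N^*(g)=\EE_{n,u\in[U]}\reg(u)\int_{[0,1]^J}\calS_{n,u}(g_{1,W_1},\ldots,g_{k,W_k})\,dt+O(K^{-1}),
\]
where $g_{i,W}=\Pi_i^{\Sigma^i}[W/M',WQ_i(t)]f_i$ and $Q_i$ is formed with $n_I=u_I$.

Fix $n,u,t$, and let $W_1,\ldots,W_k\ge K^{\sigma C_1}$ vary independently. Let $\lambda_0$ be a fixed power of $K$ with $\lambda_0\ge K^3D(u)^A$ for all $u$. Put $f^\sharp=\Pi_l^{\Sigma^l}[\lambda_0,0]f_l$. Replacing $f_l$ by $f^\sharp$ does not change $g_{l,W}$.

Apply Proposition \ref{prop:RM}, with $R$ a fixed power of $K$. Proposition \ref{prop:int}(b) supplies \eqref{eq:RMhyp}, and Lemma \ref{lem:var} bounds the variations in $L^p$ and in $L^2$. For every $\eps>0$, if $C_1$ is large enough, we obtain
\begin{equation}\label{eq:afterRM}
\Big\|\sup_{W_1,\ldots,W_k}|\calS_{n,u}(g_{1,W_1},\ldots,g_{k,W_k})|\Big\|_1
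\lesssim K^\eps\Big(\delta+\delta^{-A}\sum_{q\le\delta^{-A}}\big(K^{-1}+\|\calE_l^{qD(u)^A,L}f^\sharp\|_2\big)\Big).
\end{equation}

Suppose that $q\le K^{1/2}$. A point $\xi$ of the spectrum of $f^\sharp$ lies within $2/\lambda_0$ of a reduced fraction with denominator $q'\in(K,2K]$. If $q'\nmid qD(u)^A$, then $\|qD(u)^A\xi\|\ge1/(4K)$. The multiplier of $\calE_l^{qD(u)^A,L}$ at $\xi$ is then $O(1/K)$. If $q'\mid qD(u)^A$, then $\gcd(q',P_i^w(u))\ge K^{1/(2kA)}$ for some $i$. By Lemma \ref{lem:small} and the divisor bound, the regular $u$ with this property have density $O(K^{-\kappa/(4kA)})$. The spectral theorem now gives
\[
\EE_u\reg(u)\|\calE_l^{qD(u)^A,L}f^\sharp\|_2\lesssim K^{-c}.
\]
So the average of \eqref{eq:afterRM} is $O(K^\eps(\delta+\delta^{-2A}K^{-c}))$. Take for $\delta$ a small negative power of $K$, and then take $\eps$ small. This proves \eqref{eq:arith}.
\end{proof}

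\begin{proof}[Proof of Theorem \ref{thm:B}]
For $N\in\calN_\alpha$ let $K_N$ be the largest power of two with $K_N^{C_1}\le|N|$. Each value $K'$ is taken for $O((\log K')^r)$ boxes. Use \eqref{eq:minor} at level $K_N$, and \eqref{eq:real} and \eqref{eq:arith} at the levels between $K$ and $K_N$. Summing gives
\begin{equation}\label{eq:sum}
\Big\|\sup_{N\in\calN_\alpha,\ |N|\ge K^{C_1}}\big|\calA_N^*(f)-\calA_N^{K,M}\big|\Big\|_1\lesssim K^{-c},\qquad M=K^B .
\end{equation}
By \eqref{eq:Pi},
\[
|\calA_N^{K,M}|\lesssim K^{2k}\sum_{\theta\in\Sigma_K}\sup_{|b|\lesssim W_i}\big|\Pi_i^\theta[W_i/M,b]f_i\big| .
\]
If $\theta$ has denominator $q$, replacing $f_i$ by $\calE_i^{q,L}f_i$ changes the corresponding term by $O(KLM/W_i)$. After this change the term is at most $O(M)$ times the ergodic maximal function of $\calE_i^{q,L}f_i$. Hence, for a large $C_2$,
\begin{equation}\label{eq:last}
\Big\|\sup_{N\in\calN_\alpha,\ |N|\ge(KL)^{C_2}}|\calA_N^*(f)|\Big\|_1\lesssim K^{-c}+K^{C}\max_{q\le K}\|\calE_i^{q,L}f_i\|_2 .
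\end{equation}
By \eqref{eq:freeze}, $\calA_N(f)-\calA_N^*(f)=O(1/\min_jN_j)$. Changing each side by a factor $1+O(\eta)$ changes $\calA_N(f)$ by $O(\eta+1/\min_jN_j)$. So, with an error at most $\delta/2$, it is enough to consider $O(\delta^{-r})$ values of $\alpha$. Sum \eqref{eq:last} over these values and over the finitely many sectors, and take $K$ comparable to a large power of $1/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose first that $|f_i|\le1$. Given $\delta$, let $Q=\lceil\delta^{-C}\rceil!$, and let $f_i^Q$ be the projection of $f_i$ onto the $T_i^Q$-invariant functions. By the mean ergodic theorem, $\calE_i^{q,L}(f_i-f_i^Q)\to0$ in $L^2$ as $L\to\infty$, for every $q\le\delta^{-C}$. Telescoping and Theorem \ref{thm:B} give
\[
\Big\|\limsup_{\min_jN_j\to\infty}\big|\calA_N(f_1,\ldots,f_k)-\calA_N(f_1^Q,\ldots,f_k^Q)\big|\Big\|_1\le2k\delta .
\]
The second average converges almost everywhere, since its summand is $Q$-periodic in each $n_j$. If every $T_i$ is totally ergodic, it equals $\prod_i\int f_i\,d\mu$. As $\delta$ is arbitrary, the theorem follows for bounded functions.

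In general we may assume that all $p_i$ are finite. Let $1/p=\sum_i1/p_i<1$. H\"older's inequality gives
\[
|\calA_N(f_1,\ldots,f_k)|\le\prod_i\Big(\EE_{n\in[N]}T_i^{P_i(n)}|f_i|^{p_i/p}\Big)^{p/p_i}.
\]
The maximal function over all boxes of a linear polynomial average is bounded on $L^p(X)$ for $p>1$; see \cite{BMSW,HKLMSW}. Therefore $\|\sup_N|\calA_N(f_1,\ldots,f_k)|\|_p\lesssim\prod_i\|f_i\|_{p_i}$, and the theorem follows by density.
\end{proof}

\end{document}
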